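# The critical velocity of a trapped condensate in the Thomas–Fermi limit

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the speed at which a vortex-free flow of the trapped Gross–Pitaevskii equation ceases to be a local minimizer of the energy in the Thomas–Fermi limit $\varepsilon\to0$. The trap $V$ is two- or three-dimensional and needs no symmetry. The flow is stable if its speed on the boundary of the cloud stays below $c_*(\varepsilon|\nabla V|)^{1/3}$, and unstable if this value is exceeded at one point. The constant $c_*$ comes from the linearization at the Hastings–McLeod solution of the Painlevé-II equation. This proves the criterion for vortex nucleation proposed by Anglin. We also show that at rotation speeds much larger than $\varepsilon^{1/3}$ every stable state contains vortices, and that their number obeys Feynman's rule with an optimal error.

## 1. Introduction

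A superfluid flows without friction only below a critical velocity. In a stirred Bose–Einstein condensate, the breakdown is seen as the nucleation of vortices [24, 25]. In the frame of a trap rotating with angular speed $\Omega\ge0$, the gas is governed by the Gross–Pitaevskii equation
$$
i\varepsilon u_t=G(u):=-\varepsilon^2\Delta u+i\varepsilon\Omega A\cdot\nabla u+Vu+|u|^2u,\qquad x\in\mathbb R^d,\quad d\in\{2,3\},\tag{1.1}
$$
where $A=(-x_2,x_1)$ or $(-x_2,x_1,0)$ and $\varepsilon$ is small. The chemical potential is included in $V$.

We assume that $V$ is a *trap*. This means that $V$ is smooth, its derivatives of order at least two are bounded, $V\ge c|x|^2$ for some $c>0$ and large $|x|$, the set $D=\{V<0\}$ is nonempty and connected, and $\nabla V\neq0$ on $\Gamma=\{V=0\}$. The Thomas–Fermi density on $D$ is $\rho=-V$. We put
$$
\nabla_\Omega=\varepsilon\nabla-\tfrac i2\Omega A,\qquad W=V-\tfrac14\Omega^2|A|^2,\qquad D_\Omega=\{W<0\}.
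$$
*Stationary states* are the critical points of
$$
E(u)=\int_{\mathbb R^d}|\nabla_\Omega u|^2+W|u|^2+\tfrac12|u|^4
$$
in $\mathcal H=\{u\in H^1:\ xu\in L^2\}$. The *Morse index* of $u$ is the number of negative directions of
$$
Q_u(\xi)=\int_{\mathbb R^d}|\nabla_\Omega\xi|^2+(W+|u|^2)|\xi|^2+2(\operatorname{Re}\bar u\xi)^2 .
$$
It is zero for a local minimizer, and at most one for a local minimizer at fixed mass. Where $u\ne0$, the velocity relative to the trap is
$$
v[u]=2\varepsilon\operatorname{Im}(\nabla u/u)-\Omega A .
$$

For $\Omega=0$, the energy is minimized by a positive ground state $\eta_\varepsilon$. Gallo & Pelinovsky [14] studied a one-dimensional model of the linearization at $\eta_\varepsilon$. They proved that each eigenvalue of fixed index converges to the hydrodynamic value found by Stringari [27].

By Landau's argument, the eigenvalues also decide whether the condensate stays stable when it is set in motion. For a radial trap in the plane, $\eta_\varepsilon$ has Morse index zero exactly when $\Omega\le\inf_{n\ge1}\omega_{n,\varepsilon}/n$, where $\omega_{n,\varepsilon}$ is the lowest frequency with angular momentum $n$. For $V=|x|^2-1$, Stringari's frequencies are $2\sqrt n$, and their infimum after division by $n$ is zero. The threshold is therefore set by eigenvalues of diverging index, which the hydrodynamic approximation does not describe.

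The corresponding modes live in a layer of width $\varepsilon^{2/3}$ around $\Gamma$. There the ground state is described [10, 15, 22] by the Hastings–McLeod solution [18] of
$$
\nu''+z\nu-\nu^3=0,\qquad \nu(-\infty)=0,\qquad \nu(z)\sim\sqrt z\quad\text{as }z\to+\infty .
$$
Let $L_+=-\partial_z^2+3\nu^2-z$ and $L_-=-\partial_z^2+\nu^2-z$. The lowest frequency of a surface wave with wave number $k>0$ is
$$
\omega(k)=\inf\Big\{\langle(L_++k^2)f_1,f_1\rangle+\langle(L_-+k^2)f_2,f_2\rangle:\ f_j\in C_c^\infty(\mathbb R;\mathbb R),\ 2\langle f_1,f_2\rangle=1\Big\}.
$$
We define
$$
c_*=\inf_{k>0}\frac{\omega(k)}k\in(0,\infty),\qquad v_c(x)=c_*\big(\varepsilon|\nabla V(x)|\big)^{1/3},\quad x\in\Gamma .\tag{1.2}
$$
After the work on surface modes in [3, 9], Anglin [4] argued that vortices nucleate where the flow along the boundary exceeds $v_c$. His numerical computation gives $c_*\approx2$ in our units; we do not use this value.

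To state our results, we call *superflow* a vector field on $\overline D$ of the form
$$
v=2\varepsilon\nabla\theta-\Omega A,\qquad \theta\in C^\infty(\overline D;\mathbb R/2\pi\mathbb Z),\qquad \operatorname{div}(\rho v)=0 .
$$
There is exactly one superflow for each $\Omega$ and each homotopy class of $\theta$, and it is tangent to $\Gamma$ (Section 2.2).

**Main Theorem.** *Fix $\delta\in(0,1)$, $K\ge1$ and $M\ge0$. There are $\varepsilon_0,\kappa>0$ such that the following holds for $0<\varepsilon<\varepsilon_0$ and every superflow with $\Omega+\|v\|_{L^\infty(D)}\le K\varepsilon^{1/3}$.*

*(i) If $|v|\le(1-\delta)v_c$ everywhere on $\Gamma$, then $E$ has a local minimizer $u$, strict up to a constant phase, which has no zero in $\overline{D_\Omega}$ and satisfies $|v[u]-v|\le\varepsilon^{2/3}$ on $\overline D$.*

*(ii) Suppose that $|v(x_0)|\ge(1+\delta)v_c(x_0)$ at some $x_0\in\Gamma$. If a stationary state $u$ has no zero in $D\cap B(x_0,\varepsilon^{2/3})$ and satisfies $|v[u]-v|\le\kappa\varepsilon^{1/3}$ there, then its Morse index exceeds $M$.*

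The states in (i) are orbitally stable, because (1.1) is globally well posed in $\mathcal H$ and conserves $E$ [5]. Part (ii) assumes nothing about the density of $u$. Our second result does not assume closeness to any flow.

**Theorem 1.1.** *Suppose that $W$ is a trap for every $\Omega\in[0,\Omega_0]$, and fix $K\ge1$, $M\ge0$. There are $C,\varepsilon_0>0$ such that the following holds for $0<\varepsilon<\varepsilon_0$, $\Omega\in[0,\Omega_0]$ and every stationary state $u$ of Morse index at most $M$.*

*(a) If $\Omega\ge C\varepsilon^{1/3}$, then $u$ vanishes somewhere in $D_\Omega$.*

*(b) Suppose that the zeros of $u$ in $D_\Omega$ have $(d-1)$-dimensional Hausdorff measure zero. Let $\gamma\subset\partial D_\Omega$ be a smooth closed curve with length in $[1/K,K]$. Then there is a closed polygon $\gamma'\subset D_\Omega$, following $\gamma$ at distance at most $C\varepsilon^{2/3}$, on which $u\neq0$ and*
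$$
\Big|\deg(u,\gamma')-\frac{\Omega}{4\pi\varepsilon}\oint_\gamma A\cdot dx\Big|\le C\varepsilon^{-2/3}.\tag{1.3}
$$

For $d=2$, (1.3) says that the cloud, apart from its boundary layer, carries the total degree $\Omega|D_\Omega|/(2\pi\varepsilon)+O(\varepsilon^{-2/3})$. This is Feynman's rule. For $d=3$, it gives the same rule for the signed number of vortex lines crossing each patch of the surface. The error is optimal, as the vortex-free states of the Main Theorem show.

**Remark.** *The instability in (ii) is energetic, as in Landau's criterion; it need not be dynamical. We do not identify the best constant in Theorem 1.1(a). Between the threshold of the Main Theorem and $C\varepsilon^{1/3}$, we do not exclude stable zero-free states whose velocity is not close to a superflow.*

Here are three cases in which the threshold is explicit.

- **Eigenvalues of the ground state.** If $d=2$, $V$ is radial and $D$ is a disc of radius $R$, then (Section 3.5)
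$$
\inf_{n\ge1}\frac{\omega_{n,\varepsilon}}n=(c_*+o(1))\frac{(\varepsilon V'(R))^{1/3}}R .\tag{1.4}
$$
- **Rotating harmonic traps.** Let $V=\sum_jx_j^2/R_j^2-1$ with $R_2\le R_1$. The superflow is horizontal and equals $\Omega(R_1^{-2}+R_2^{-2})^{-1}(\partial_2V,-\partial_1V)$. It becomes unstable first at the ends of the $x_2$-axis, when
$$
\Omega\sim c_*(R_1^{-2}+R_2^{-2})(R_2/2)^{2/3}\varepsilon^{1/3}.
$$
- **Persistent currents.** Let $d=2$, $\Omega=0$, $V$ be radial and $D=\{R_1<|x|<R_2\}$. The current with winding number $n$ loses stability when
$$
|n|\sim\tfrac12c_*\varepsilon^{-2/3}\min_jR_j|V'(R_j)|^{1/3}.
$$
The role of surface modes in this problem was pointed out in [11].

Earlier rigorous work on rotating traps deals mainly with global minimizers. These acquire vortices at the much smaller speed $\Omega\approx\varepsilon|\log\varepsilon|$; see Ignat & Millot [19] and Aftalion, Jerrard & Royo-Letelier [2]. Their vortex density is obtained from energy estimates [8, 20], which are not available for arbitrary stable states.

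Metastable branches were constructed by Serfaty [26] for a superfluid in a hard container, and by Bonnet, Chapman & Monneau [7] for superconductors. Aftalion & Blanc [1] constructed slow vortex-free flows past an obstacle in the Painlevé layer. We know of no earlier proof of the criterion (1.2), or of the order $\varepsilon^{1/3}$.

Section 2 treats the limiting problems. The Main Theorem is proved in Section 3 and Theorem 1.1 in Section 4. Two technical lemmas are proved in the Appendix.

**Notations.** We set $h=\varepsilon^{2/3}$, $\Lambda=\log^2(1/h)$ and $\langle z\rangle=(1+z^2)^{1/2}$. Constants in $\lesssim$ and $O(\cdot)$ are independent of small $\varepsilon$ and of the superflow, once $K$ and $\delta$ are fixed. The symbol $O(h^\infty)$ means $O(h^N)$ for every $N$. We write $\|\cdot\|$ for the $L^2$ norm, and $\|\xi\|_{\mathcal H}^2=\|\varepsilon\nabla\xi\|^2+\|\langle x\rangle\xi\|^2$.

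## 2. Preliminaries

### 2.1. The operators $L_+$ and $L_-$

We use the following facts from [18], [12] and [15, Proposition 2.1 and Lemma 2.2]. The function $\nu$ is positive and increasing, and $\inf(3\nu^2-z)>0$. As $z\to+\infty$, it has an expansion $\sqrt z\,(1-\frac18z^{-3}+\dots)$ which may be differentiated term by term. As $z\to-\infty$, $\nu$ and $\nu'$ are asymptotic to $\sqrt2\operatorname{Ai}(-z)$ and its derivative.

Put $p=\nu'/\nu$, so that $p'+p^2=\nu^2-z$. On $z\ge0$, the functions $p$, $\nu^2-z$ and $zp-\frac12$ are symbols of order $-1$, $-2$ and $-3$. On $z\le0$, they grow at most polynomially, as do their derivatives. Moreover,
$$
\langle L_-\nu s,\nu s\rangle=\int\nu^2|s'|^2,\qquad
\langle L_+\nu a,\nu a\rangle=\int\nu^2\big(|a'|^2+2\nu^2|a|^2\big)\gtrsim\int\langle z\rangle\nu^2|a|^2 .\tag{2.1}
$$
In particular $L_-\ge0$ and $L_+\ge\mu$ for some $\mu>0$. Hence $\omega(k)\ge k\sqrt\mu$, which shows that $c_*>0$.

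Phase perturbations are controlled only through their gradient, so cutting them off is costly. We shall cut off the gradient itself. This requires a form of Landau's inequality for fields that are only approximately curl-free. Write points of $\mathbb R^d$ as $(Y,z)$ and put
$$
\mathcal N_0(a,F)=\int_{\mathbb R^d}\nu^2\big(|\nabla a|^2+2\nu^2|a|^2+|F|^2\big).
$$

**Lemma 2.1.** *For every $\tau>0$ there is $C_\tau$ such that*
$$
2\Big|\int\nu^2a\,e\cdot F\Big|\le(c_*^{-1}+\tau)\,\mathcal N_0(a,F)+C_\tau\int\nu^2|\operatorname{curl}F|^2
$$
*for all unit vectors $e$ orthogonal to the $z$-axis and all compactly supported $a\in H^1$, $F\in L^2$ with $\operatorname{curl}F\in L^2$.*

**Proof.** By Plancherel's theorem in $Y$, it suffices to work at a fixed frequency $k\in\mathbb R^{d-1}$. We keep the names $a$, $F=(F_Y,F_z)$ and $\mathcal N_0$ for the transformed quantities. Let $\|\cdot\|_\nu$ be the norm of $L^2(\nu^2dz)$ and $R=\|\operatorname{curl}F\|_\nu$.

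For $T\ge1$ and any $f$,
$$
\|\langle z\rangle^{-1/2}f\|_\nu\le CT^{-1/2}\|f\|_\nu+C_T\|f'\|_\nu .\tag{2.2}
$$
Indeed, the region $|z|>T$ contributes at most $T^{-1/2}\|f\|_\nu$. The $\nu^2$-weighted mean $\bar f$ on $[-T,T]$ satisfies $|\bar f|\lesssim T^{-1}\|f\|_\nu$, and $|f-\bar f|\le C_T\|f'\|_\nu$ on that interval. Finally, $\int_{-T}^T\langle z\rangle^{-1}\nu^2\lesssim T$.

Since $\|F_Y'\|_\nu\le R+|k|\|F_z\|_\nu$, (2.1) and (2.2) give
$$
|\langle a,e\cdot F\rangle_\nu|\lesssim\mathcal N_0^{1/2}\big((T^{-1/2}+C_T|k|)\|F\|_\nu+C_TR\big).
$$
Choosing $T$ large and then $k_0$ small proves the claim for $|k|\le k_0$.

For $|k|>k_0$, set $s=-ik\cdot F_Y/|k|^2$. Then $F_Y-iks$ is the component of $F_Y$ orthogonal to $k$, and
$$
s'-F_z=-ik\cdot(F_Y'-ikF_z)/|k|^2.
$$
Thus $\nabla s=(iks,s')$ satisfies $\|\nabla s-F\|_\nu\lesssim R/k_0$. By (1.2) and (2.1),
$$
2|k|\,|\langle a,s\rangle_\nu|\le c_*^{-1}\mathcal N_0(a,\nabla s).
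$$
Replacing $\nabla s$ by $F$ and using Young's inequality ends the proof. ∎

Let $\mathcal T=\partial_z^2+2p\,\partial_z$, so that $\nu(\mathcal T-2\nu^2)b=-L_+(\nu b)$. The next lemma is a variant of [15, Lemma 2.1].

**Lemma 2.2.** *For $f\in C_c^\infty(\mathbb R)$, let $b=-\nu^{-1}L_+^{-1}(\nu f)$, so that $(\mathcal T-2\nu^2)b=f$. For each $j$ there are $n$ and $C$, independent of $f$, such that*
$$
|b^{(j)}(z)|\le C\max_{i\le n}\|\langle z\rangle^if^{(i)}\|_{L^\infty}\times\begin{cases}\langle z\rangle^{-1-j},&z\ge0,\\ \langle z\rangle^{n},&z\le0.\end{cases}
$$

The proof is given in Appendix A.1.

### 2.2. The operator $\operatorname{div}(\rho\nabla)$ and its inverse

Baouendi & Goulaouic [6] proved that the variational solution of $-\operatorname{div}(\rho\nabla\chi)+\rho\chi=f$ in $D$, with no boundary condition, satisfies $\|\chi\|_{H^{j+1}}\lesssim\|f\|_{H^j}$ for all $j\ge0$. We combine this with the Lax–Milgram theorem and the Hardy–Poincaré inequality $\inf_c\|\chi-c\|_{L^2(D)}\lesssim\|\sqrt\rho\,\nabla\chi\|_{L^2(D)}$, and obtain the following.

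**Lemma 2.3.** *If $f\in C^\infty(\overline D)$ and $\int_Df=0$, then $\operatorname{div}(\rho\nabla\chi)=f$ has a unique solution $\chi\in C^\infty(\overline D)$ of mean zero. It depends continuously on $f$ in $C^\infty(\overline D)$.*

This gives the existence and uniqueness of a superflow in each homotopy class. The identity $v\cdot\nabla\rho=-\rho\operatorname{div}v$ shows that $v$ is tangent to $\Gamma$.

We write $\Omega=h^{1/2}\beta$ and $v=h^{1/2}w$. Consider all pairs $(\beta,w)$ with $w$ smooth, $\operatorname{curl}(w+\beta A)=0$ and $\operatorname{div}(\rho w)=0$. They form a finite-dimensional space, since each is determined by $\beta$ and the periods of $w+\beta A$. We extend a basis of this space to a tubular neighbourhood of $\overline D$, keeping $w+\beta A$ curl-free. Then $\theta$ extends as well. Under the hypothesis of the Main Theorem, all derivatives of $w$ are bounded uniformly.

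### 2.3. Limits of stationary states near the boundary

We need the Keller–Osserman bound [21]: if $f\ge0$ is continuous and $\Delta f\ge f^3$ in the sense of distributions on $B(X,R)$, then $f(X)\le C/R$.

**Lemma 2.4.** *Consider a sequence $\varepsilon\to0$, with $\Omega$ bounded, of stationary states $u$ of Morse index at most $M$. Let $x_\varepsilon$ be bounded, with $W(x_\varepsilon)=O(h)$ and $|\nabla W(x_\varepsilon)|\gtrsim1$. Along a subsequence,*
$$
\psi_\varepsilon(X)=h^{-1/2}u(x_\varepsilon+hX)\exp\Big(-\frac{i\Omega h}{2\varepsilon}A(x_\varepsilon)\cdot X\Big)
$$
*converges in $C^\infty_{\rm loc}$ to a real-analytic solution $\psi\not\equiv0$ of $\Delta\psi=(W_0+|\psi|^2)\psi$. Here $W_0$ is the affine function $\lim h^{-1}W(x_\varepsilon+hX)$. The form*
$$
\int|\nabla\xi|^2+(W_0+|\psi|^2)|\xi|^2+2(\operatorname{Re}\bar\psi\xi)^2\tag{2.3}
$$
*has at most $M$ negative directions in $C_c^\infty(\mathbb R^d)$.*

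**Proof.** Since $A$ is linear,
$$
\big(\nabla-\tfrac i2\Omega h^{1/2}A(X)\big)^2\psi_\varepsilon=\big(h^{-1}W(x_\varepsilon+hX)+|\psi_\varepsilon|^2\big)\psi_\varepsilon .
$$
On any fixed ball, Kato's inequality gives $\Delta|\psi_\varepsilon|\ge|\psi_\varepsilon|^3-C^2|\psi_\varepsilon|$. So the Keller–Osserman bound applies to $(|\psi_\varepsilon|-C)_+$, and $\psi_\varepsilon$ is locally bounded. Elliptic regularity gives the convergence and the analyticity of the limit.

The rescaled forms $Q_u$ converge to (2.3) on each finite-dimensional subspace of $C_c^\infty$, which proves the bound on the index. If $\psi\equiv0$, the index of (2.3) is infinite, because $W_0$ is affine and nonconstant. Hence $\psi\not\equiv0$. ∎

## 3. Proof of the Main Theorem

### 3.1. An approximate solution to all orders

We look for $u$ in the form $\exp(\ell+i\theta+i\chi/h)$ with real $\ell$ and $\chi$. Its velocity is $h^{1/2}\tilde w$, where $\tilde w=w+2\nabla\chi$. A direct computation gives $G(u)=-(\mathcal B+ih^2\mathcal C)u$, with
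$$
\mathcal B=h^3(\Delta\ell+|\nabla\ell|^2)-e^{2\ell}-W-\tfrac h4|\tilde w|^2,\qquad
\mathcal C=\tilde w\cdot\nabla\ell+\tfrac12\operatorname{div}\tilde w .
$$
Near $\overline D$, define
$$
g=(|\nabla V|^2+V^2)^{1/3},\qquad \phi=-\frac{W+\frac h4|w|^2}g,\qquad z=\frac\phi h,\qquad e^{\ell_0}=(hg)^{1/2}\nu(z).
$$
Then $\phi=-V/g+O(h)$ in $C^\infty$. We work on $D_h=\{z>-3\Lambda\}$, which contains $\overline{D_\Omega}$. In the collar $D_h\cap\{\phi<\sigma_0\}$, with $\sigma_0$ small and fixed, we use the coordinates $(y,\phi)$, where $y$ is the nearest point of $\Gamma$.

The following classes express matched asymptotic expansions through conormal estimates, in the manner described in [17]. Let $r=(h^2+\phi^2)^{1/2}$. We write $f\in\mathcal O^{q,m}$ if, for all $\tau>0$, $\alpha$ and $j$,
$$
|\partial_y^\alpha\partial_\phi^jf|\lesssim h^{q-\tau}r^{m-j}\ \text{ in the collar},\qquad |\partial_x^\alpha f|\lesssim h^{q-\tau}\ \text{ on }\{\phi\ge\sigma_0/2\}.
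$$
Indices add under multiplication, $\nabla$ maps $\mathcal O^{q,m}$ to $\mathcal O^{q,m-1}$, and
$$
\mathcal O^{q+1,m-1}\subset\mathcal O^{q,m}\subset\mathcal O^{q,m-1}.
$$
Polynomial growth for $-3\Lambda<z<0$ is absorbed by $h^{-\tau}$. So Section 2.1 gives
$$
e^{2\ell_0}\in\mathcal O^{0,1},\quad h^{-1}p\in\mathcal O^{0,-1},\quad \nabla\ell_0\in\mathcal O^{0,-1},\quad h(\nu^2-z)\in\mathcal O^{3,-2},\quad zp-\tfrac12\in\mathcal O^{3,-3}.
$$
On $\Gamma$ we have $|\nabla(V/g)|^2=g$ and $w\cdot\nabla V=0$. Hence $|\nabla\phi|^2-g$ and $w\cdot\nabla\phi$ belong to $\mathcal O^{0,1}$.

We record one computation. Let $F$ and $f$ be bounded in $C^\infty(D_h)$, with $\operatorname{div}(\rho F)=2\rho f$ in $D$. Then
$$
F\cdot\nabla\ell_0+\tfrac12\operatorname{div}F-f\in\mathcal O^{1,-1}.\tag{3.1}
$$
Indeed, $F\cdot\nabla V=(2f-\operatorname{div}F)V$ holds in $D$, and therefore in $D_h$ up to $O(h^\infty)$ in $C^\infty$. It follows that
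$$
F\cdot\nabla\phi=\lambda\phi+\mathcal O^{1,0},\qquad\lambda=2f-\operatorname{div}F-F\cdot\nabla\log g.
$$
So $F\cdot\nabla\ell_0=\lambda zp+\frac12F\cdot\nabla\log g+\mathcal O^{1,-1}$, and we may replace $zp$ by $\frac12$.

Let $\mathcal P=\Delta+2\nabla\ell_0\cdot\nabla$.

**Lemma 3.1.** *(a) If $f\in\mathcal O^{q,0}$, there is $b\in\mathcal O^{q,-1}$ such that $h^3\mathcal Pb-2e^{2\ell_0}b-f\in\mathcal O^{q+1,0}$.*

*(b) If $f\in\mathcal O^{q,-1}$, there are a function $\chi$ with $\nabla\chi\in\mathcal O^{q,0}$ and a number $c_h$ such that $\mathcal P\chi-f-c_h\in\mathcal O^{q+1,-1}$.*

The proof is given in Appendix A.2.

**Lemma 3.2.** *For every integer $q\ge1$ there are $b\in\mathcal O^{2,-1}$ and $\chi$, with $\nabla\chi\in\mathcal O^{1,0}$, such that $\ell=\ell_0+b$ and $\chi$ give $\mathcal B\in\mathcal O^{q+1,0}$ and $\mathcal C\in\mathcal O^{q,-1}$.*

**Proof.** For $q=1$, take $b=\chi=0$. The Riccati equation for $p$ gives
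$$
\mathcal B=h(\nu^2-z)(|\nabla\phi|^2-g)+\mathcal O^{3,-1}\subset\mathcal O^{3,-1}\subset\mathcal O^{2,0},
$$
and (3.1) with $F=w$, $f=0$ gives $\mathcal C\in\mathcal O^{1,-1}$. We pass from $q$ to $q+1$ in two steps.

First add to $\chi$ the function $\chi_1$ given by Lemma 3.1(b) for $f=-\mathcal C$. Then $\mathcal B$ changes by
$$
-h(\tilde w\cdot\nabla\chi_1+|\nabla\chi_1|^2)\in\mathcal O^{q+1,0},
$$
and $\mathcal C$ changes by $\mathcal P\chi_1+2\nabla b\cdot\nabla\chi_1$. The last term lies in $\mathcal O^{q+2,-2}$, so the new $\mathcal C$ belongs to $c_h+\mathcal O^{q+1,-1}$. On the other hand,
$$
\int_{D_h}e^{2\ell}\mathcal C=\tfrac12\int_{D_h}\operatorname{div}(e^{2\ell}\tilde w)=O(h^\infty).
$$
Thus $c_h\in\mathcal O^{q+1,0}$, and the new $\mathcal C$ belongs to $\mathcal O^{q+1,-1}$.

Next add to $b$ the function $b_1\in\mathcal O^{q+1,-1}$ given by Lemma 3.1(a) for $f=-\mathcal B$. Modulo $\mathcal O^{q+2,0}$, the new $\mathcal B$ equals
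$$
h^3(2\nabla b+\nabla b_1)\cdot\nabla b_1-e^{2\ell_0}\big(e^{2b}(e^{2b_1}-1)-2b_1\big).
$$
The two terms lie in $\mathcal O^{q+6,-4}$ and $\mathcal O^{q+3,-1}$, and both classes are contained in $\mathcal O^{q+2,0}$. The change in $\mathcal C$ is $\tilde w\cdot\nabla b_1$. It belongs to $\mathcal O^{q+1,-1}$ because $\tilde w\cdot\nabla\phi\in\mathcal O^{0,1}$. ∎

Fix $q$ so that $|\mathcal B|+|\mathcal C|\lesssim h^{20}$. Let $U$ be $\exp(\ell+i\theta+i\chi/h)$ multiplied by a cut-off in $z/\Lambda$ that equals one for $z\ge-2\Lambda$ and is supported in $D_h$. Since $\nu(-2\Lambda)=O(h^\infty)$,
$$
\|G(U)\|+\|G(U)\|_{L^\infty}\lesssim h^{20}.\tag{3.2}
$$
On $\{z\ge-2\Lambda\}$ we also have
$$
|U|^2=hg\,\nu^2(z)\big(1+O(h^{3/4})\big),\qquad \tilde w=w+O(h^{3/4}).\tag{3.3}
$$

### 3.2. The form $Q_U$ below the critical velocity

**Lemma 3.3.** *Suppose that $|v|\le(1-\delta)v_c$ on $\Gamma$. Then $Q_U(\xi)\gtrsim h^3\|\xi\|_{\mathcal H}^2$ for all $\xi$ in*
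$$
\mathcal H_U=\Big\{\xi\in\mathcal H:\ \operatorname{Im}\int\bar U\xi=0\Big\}.
$$

**Proof.** *Step 1: hydrodynamic variables.* Suppose first that $\xi\in\mathcal H$ is supported in $\{z\ge-\Lambda\}$. As in the splitting of Lassoued & Mironescu [23], write $\xi=U(a+is)$ with real $a,s$. Integration by parts gives
$$
Q_U(\xi)=\int|U|^2\Big[h^3(|\nabla a|^2+|\nabla s|^2)+2|U|^2a^2+h^2\tilde w\cdot(a\nabla s-s\nabla a)-\mathcal B(a^2+s^2)\Big].
$$
Since $\operatorname{div}(|U|^2\tilde w)=2|U|^2\mathcal C$ on the support of $\xi$, one more integration yields
$$
Q_U(\xi)=\mathcal N(a,\nabla s)+\mathcal X(a,\nabla s)+O(h^{20})\|\xi\|^2,\tag{3.4}
$$
where
$$
\mathcal N(a,F)=\int|U|^2\big[h^3(|\nabla a|^2+|F|^2)+2|U|^2a^2\big],\qquad
\mathcal X(a,F)=2h^2\int|U|^2a\,\tilde w\cdot F .
$$

*Step 2: the cross term.* Take smooth functions $\zeta_j$, independent of $h$, with $\sum\zeta_j^2=1$ near $\overline D$. Let $\zeta_0$ be supported in $D$, and let $\zeta_j$, $j\ge1$, be supported in a ball of small radius $\sigma$ about a point $x_j\in\Gamma$. Denote by $\mathcal N_j$, $\mathcal X_j$ the values of $\mathcal N$, $\mathcal X$ at $(\zeta_ja,\zeta_j\nabla s)$. Then
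$$
\mathcal X(a,\nabla s)=\sum_j\mathcal X_j,\qquad \sum_j\mathcal N_j\le\mathcal N(a,\nabla s)+C_\sigma h^3\|Ua\|^2 .\tag{3.5}
$$
On the support of $\zeta_0$, $|U|$ is bounded below, so $|\mathcal X_0|\le C_\sigma h^{1/2}\mathcal N_0$.

For $j\ge1$, let $g_j=g(x_j)=|\nabla V(x_j)|^{2/3}$. We use the coordinates $(Y,z)$, where $Y$ is the projection of $g_j^{1/2}(x-x_j)/h$ onto the tangent space of $\Gamma$ at $x_j$. Their Jacobian matrix is $g_j^{1/2}/h$ times a matrix within $O(\sigma+h)$ of an orthogonal one. Let $F_j$ be the one-form $\zeta_j\,ds$ in these coordinates.

By (3.3), after division by a common positive constant, $\mathcal N_j$ and $\mathcal X_j$ become
$$
\mathcal N_0(\zeta_ja,F_j)\qquad\text{and}\qquad 2g_j^{-1/2}\int\nu^2\zeta_ja\;w(x_j)\cdot F_j .
$$
By (2.1), both errors are at most $(C\sigma+o(1))\,\mathcal N_0(\zeta_ja,F_j)$.

The vector $w(x_j)$ is tangent to $\Gamma$, and our hypothesis reads $g_j^{-1/2}|w(x_j)|\le(1-\delta)c_*$. In the new coordinates,
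$$
|\operatorname{curl}F_j|=|d\zeta_j\wedge ds|\le C_\sigma h|ds|.
$$
Lemma 2.1 therefore gives
$$
|\mathcal X_j|\le\big(1-\delta+C\tau+C\sigma+o(1)\big)\mathcal N_j+C_{\tau,\sigma}h^2\mathcal N(a,\nabla s).
$$
By (2.1) we also have $h\|U\zeta_ja\|^2\lesssim\mathcal N_j$, so the last term in (3.5) is $O(h^2)\sum\mathcal N_j$. Fixing $\tau$ and $\sigma$ small, we obtain for small $h$
$$
|\mathcal X(a,\nabla s)|\le(1-\tfrac\delta2)\,\mathcal N(a,\nabla s),\qquad h\|Ua\|^2\lesssim\mathcal N(a,\nabla s).\tag{3.6}
$$

*Step 3: the Poincaré inequality.* Since $\nu$ is increasing, for $\phi_1<\phi_2$ in the collar
$$
\nu^2(\phi_1/h)\,|s(y,\phi_1)-s(y,\phi_2)|^2\lesssim\int_{\phi_1}^{\phi_2}\nu^2|\partial_\phi s|^2\,d\phi .
$$
We average over $\phi_2\in(\sigma_0/2,\sigma_0)$ and use the ordinary Poincaré inequality on $\{\phi>\sigma_0/2\}$. This gives $\|U(s-s_0)\|\lesssim\|U\nabla s\|$ for some constant $s_0$. With (3.4) and (3.6), it follows that
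$$
Q_U(\xi)\ge ch^3\operatorname{dist}_{L^2}(\xi,i\mathbb RU)^2-Ch^{20}\|\xi\|^2 .\tag{3.7}
$$

*Step 4: the exterior region.* Let now $\xi\in\mathcal H$ be arbitrary. Put
$$
\vartheta=\frac\pi2\,\frac{(e^{-z-\Lambda}-e^{-\Lambda/2})_+}{1-e^{-\Lambda/2}}\quad\text{on }\{z\ge-\Lambda\},\qquad \vartheta=\frac\pi2\quad\text{elsewhere},
$$
and $\xi_1=\xi\cos\vartheta$, $\xi_2=\xi\sin\vartheta$. Then
$$
Q_U(\xi)=Q_U(\xi_1)+Q_U(\xi_2)-\varepsilon^2\|\xi\nabla\vartheta\|^2 .
$$
Since $|\partial_z\vartheta|\le\vartheta+O(h^\infty)$, we have $\varepsilon^2\|\xi\nabla\vartheta\|^2\lesssim h\|\xi_2\|^2+h^{20}\|\xi\|^2$. On the support of $\xi_2$ we have $W\gtrsim h\Lambda$, so $Q_U(\xi_2)\gtrsim h\Lambda\|\xi_2\|^2$. Applying (3.7) to $\xi_1$, we see that (3.7) holds for every $\xi\in\mathcal H$.

Hence $Q_U(\xi)\gtrsim h^3\|\xi\|^2$ on $\mathcal H_U$. Combining this with $Q_U(\xi)\ge c\|\xi\|_{\mathcal H}^2-C\|\xi\|^2$ proves the lemma. ∎

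### 3.3. Existence of the stable state

We prove part (i). For $\|\xi\|_{\mathcal H}\le h^{10}$, Sobolev's inequality gives
$$
|Q_{U+\xi}(f)-Q_U(f)|\lesssim\varepsilon^{-3}h^{10}\|f\|_{\mathcal H}^2=h^{11/2}\|f\|_{\mathcal H}^2 .
$$
By Lemma 3.3, $\xi\mapsto E(U+\xi)$ is uniformly convex on the ball of radius $h^{10}$ in $\mathcal H_U$, with modulus $\gtrsim h^3$. By (3.2), its unique minimizer satisfies $\|\xi\|_{\mathcal H}\lesssim h^{17}$, and so is an interior point.

Thus $u=U+\xi$ solves $G(u)=i\lambda U$ for some real $\lambda$. Since $\operatorname{Im}\int\bar u\,G(u)=0$ and $\operatorname{Re}\int\bar uU\neq0$, we get $\lambda=0$. Every function close to $u$ can be moved into $U+\mathcal H_U$ by a small constant phase. So $u$ is a local minimizer of $E$, strict up to phase.

Interior elliptic estimates for $\xi$, first in $H^2$ and then in $W^{2,6}$, give $\|\xi\|_{C^1(D_h)}\lesssim h^{11}$. On $\overline{D_\Omega}$ we have $z\ge-C$, hence $|U|\gtrsim h^{1/2}$ and $|\nabla U|\lesssim h^{-1}$. Therefore $u$ has no zero there. By (3.3),
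$$
|v[u]-v|\lesssim h^{5/4}\quad\text{on }\overline D,
$$
which is smaller than $h=\varepsilon^{2/3}$ for small $\varepsilon$. This proves (i). ∎

### 3.4. Instability above the critical velocity

Suppose that (ii) is false. Then there are sequences $\varepsilon\to0$ and $\kappa\to0$, with superflows, points $x_\varepsilon\in\Gamma$ and states of Morse index at most $M$ that satisfy its hypotheses. We may assume that $x_\varepsilon\to x_*$ and $w(x_\varepsilon)\to w_*$. The vector $w_*$ is orthogonal to $\nabla V(x_*)$, and
$$
c:=|w_*|\,|\nabla V(x_*)|^{-1/3}\ge(1+\delta)c_* .
$$

Lemma 2.4 applies and gives a limit $\psi$, with $\nabla W_0=\nabla V(x_*)$. The hypothesis on $v[u]$ says that $\operatorname{Im}(\nabla\psi_\varepsilon/\psi_\varepsilon)\to w_*/2$ locally uniformly on an open half-ball. After multiplication by a constant phase, $f=e^{-iw_*\cdot X/2}\psi$ is therefore real on that half-ball. By analyticity it is real everywhere.

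The real part of the equation for $\psi$ reads
$$
\Delta f=\big(W_0+\tfrac14|w_*|^2+f^2\big)f.
$$
After a rigid motion and a rescaling by $|\nabla V(x_*)|^{1/3}$, it becomes $\Delta f=(f^2-z)f$, with $w_*$ in the direction of $Y_1$. On perturbations $e^{iw_*\cdot X/2}(\xi_1+i\xi_2)$, the form (2.3) becomes a positive multiple of
$$
q_f=\int|\nabla\xi_1|^2+(3f^2-z)\xi_1^2+|\nabla\xi_2|^2+(f^2-z)\xi_2^2+2c\,\xi_1\partial_{Y_1}\xi_2 .
$$

We claim that $|f|\le\nu$. By Kato's inequality, $m=(|f|-\nu)_+$ satisfies
$$
\Delta m\ge(3\nu^2-z+3\nu m+m^2)\,m\ge m^3\quad\text{in }\mathbb R^d .
$$
The Keller–Osserman bound with $R\to\infty$ gives $m=0$. Consequently $q_f\le q_\nu$.

Since $c>c_*$, there are $k>0$ and real $f_1,f_2\in C_c^\infty(\mathbb R)$ with
$$
\langle(L_++k^2)f_1,f_1\rangle+\langle(L_-+k^2)f_2,f_2\rangle<2ck\langle f_1,f_2\rangle .
$$
Take a nonzero real $\zeta\in C_c^\infty(\mathbb R^{d-1})$ and set
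$$
\xi_1=\zeta(Y/R)f_1(z)\cos kY_1,\qquad \xi_2=-\zeta(Y/R)f_2(z)\sin kY_1 .
$$
Then $R^{1-d}q_\nu$ has a negative limit as $R\to\infty$. The form $q_\nu$ is invariant under translations in $Y$, so disjointly supported translates give infinitely many negative directions of $q_f$. This contradicts Lemma 2.4 and completes the proof of the Main Theorem. ∎

### 3.5. Eigenvalues of the radial ground state

We prove (1.4). In this case $v=-\Omega A$ and $\phi=-V/g$. For radial $\ell$ and $\chi=0$, we have $\mathcal C=0$, and $\mathcal B$ does not depend on $\Omega$. Only the second step of Lemma 3.2 is needed, so $U$ can be taken real, radial and independent of $\Omega$.

For $\Omega=0$, the state $u$ of Section 3.3 is real and radial by uniqueness. Testing $Q_u$ with imaginary functions shows that $L_-^\varepsilon=-\varepsilon^2\Delta+V+u^2\ge0$. The identity
$$
E(f)-E(u)=\langle L_-^\varepsilon f,f\rangle+\tfrac12\big\||f|^2-u^2\big\|^2
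$$
then shows that $u=\eta_\varepsilon$. This state is stationary for every $\Omega$, and $v[\eta_\varepsilon]=v$. Under the hypothesis of (i), convexity identifies it with the minimizer of Section 3.3. Under the hypothesis of (ii), its Morse index is positive.

It remains to relate the index to the frequencies. Let $L_+^\varepsilon=L_-^\varepsilon+2\eta_\varepsilon^2$, and let $L^\varepsilon_{\pm,n}$ be the radial operators with angular momentum $n$. In polar coordinates, for $\xi=f_1\cos n\varphi+if_2\sin n\varphi$, the value $Q_{\eta_\varepsilon}(\xi)$ is a positive multiple of
$$
\langle L^\varepsilon_{+,n}f_1,f_1\rangle+\langle L^\varepsilon_{-,n}f_2,f_2\rangle-2\varepsilon\Omega n\langle f_1,f_2\rangle .
$$
This form is nonnegative exactly when $\Omega n\le\omega_{n,\varepsilon}$, where $(\varepsilon\omega_{n,\varepsilon})^2$ is the lowest eigenvalue of $L^\varepsilon_{+,n}L^\varepsilon_{-,n}$. The form $Q_{\eta_\varepsilon}$ is the direct sum of these forms, their rotated copies and a nonnegative radial part. This proves (1.4).

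## 4. Vortices of stable states

We prove Theorem 1.1, starting with part (b). Choose consecutive points $x_1,\dots,x_J$ on $\gamma$, separated by arcs of length between $10h$ and $20h$. Then $J\lesssim h^{-1}$.

Let $B_j$ be the ball of radius $h$ whose centre lies at distance $2h$ from $x_j$ along the inner normal. For small $h$, the convex hull of $B_j\cup B_{j+1}$ is contained in $D_\Omega$. The sets
$$
B_j'=\Big\{x\in B_j:\ |u(x)|>\tfrac12\sup_{B_j}|u|\Big\}
$$
are open and nonempty.

The radial projection of the zero set from a point of $B_j'$ has measure zero on the sphere. By Fubini's theorem, we can choose $p_j\in B_j'$ so that $u$ does not vanish on the closed polygon $\gamma'$ with vertices $p_j$. For $d=2$, this polygon is simple if $\gamma$ is.

**Lemma 4.1.** *There is $C$, depending only on $V$, $\Omega_0$ and $M$, such that for small $\varepsilon$ and all $j$*
$$
\Big|\int_{[p_j,p_{j+1}]}\Big(\operatorname{Im}\frac{\nabla u}u-\frac\Omega{2\varepsilon}A\Big)\cdot dx\Big|\le C .
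$$

**Proof.** Otherwise the integral is unbounded along a sequence $\varepsilon\to0$ of states and segments. We apply Lemma 2.4 at the points $x_j$. Up to $O(h^{1/2})$, the integral is the increment of $\arg\psi_\varepsilon$ along the rescaled segment $[P_\varepsilon,P_\varepsilon']$. We may assume that the endpoints converge to $P,P'$, and that the rescaled balls $B_j$ converge to a unit ball $B$.

Since $\psi$ is analytic and not identically zero,
$$
|\psi(P)|\ge\tfrac12\sup_B|\psi|>0.
$$
After a constant change of phase, $\operatorname{Re}\psi(P)\ne0$. The analytic function $t\mapsto\operatorname{Re}\psi(P+t(P'-P))$ then has a finite number $n$ of zeros in $[0,1]$, counted with multiplicity.

By $C^\infty$ convergence and Rolle's theorem, $\operatorname{Re}\psi_\varepsilon$ has at most $n$ zeros on $[P_\varepsilon,P_\varepsilon']$ for small $\varepsilon$. They divide the segment into at most $n+1$ pieces, and on each piece $\arg\psi_\varepsilon$ changes by at most $\pi$. The increment is thus at most $(n+1)\pi$, a contradiction. ∎

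Summing over $j$, we find
$$
2\pi\deg(u,\gamma')=\frac\Omega{2\varepsilon}\oint_{\gamma'}A\cdot dx+O(h^{-1}).
$$
By Stokes' theorem, replacing $\gamma'$ by $\gamma$ changes the line integral by $O(Jh^2)=O(h)$. Since $h/\varepsilon=h^{-1/2}$, this proves (1.3).

For part (a), suppose that $u$ has no zero in $D_\Omega$, so that (b) applies.

If $d=2$, we apply (b) to every component of $\partial D_\Omega$, with the boundary orientation. The degrees add up to zero, while the line integrals add up to $2|D_\Omega|$.

If $d=3$, we take a cap of $\partial D_\Omega$ around a point where $x_3$ is maximal, whose horizontal projection is a disc of fixed small radius. Let $\gamma$ be its boundary. Then $\gamma'$ is contractible in $D_\Omega$, so $\deg(u,\gamma')=0$, while $|\oint_\gamma A\cdot dx|$ is twice the area of the disc.

In both cases (1.3) gives $\Omega/\varepsilon\lesssim\varepsilon^{-2/3}$, that is, $\Omega\lesssim\varepsilon^{1/3}$. This proves Theorem 1.1. ∎

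## A. Appendix

### A.1. Proof of Lemma 2.2

Let $\zeta$ be smooth, with $\zeta=0$ for $z\le0$ and $\zeta=1$ for $z\ge1$. Starting from $f_0=f$, define
$$
b_i=-\frac{\zeta f_i}{2\nu^2},\qquad f_{i+1}=f_i-(\mathcal T-2\nu^2)b_i=(1-\zeta)f_i-\mathcal Tb_i .
$$
On $z\ge0$, $f_i$ and $b_i$ are symbols of order $-3i$ and $-3i-1$, with bounds controlled by finitely many of the seminorms of $f$ in the statement. On $z\le0$, $f_i=f$ and $b_i=0$. For every $k$,
$$
b=\sum_{i<k}b_i-\nu^{-1}L_+^{-1}(\nu f_k).
$$

The potential of $L_+$ is comparable to $\langle z\rangle$ and has bounded derivatives. Commuting with $z$ and $\partial_z$ shows that $L_+^{-1}$ is continuous on the Schwartz space. Any given Schwartz seminorm of $\nu f_k$ is controlled once $k$ is large. This proves the bounds for $z\ge0$.

Differentiating the Painlevé equation gives $L_+\nu'=\nu$. The maximum principle then yields $|\nu b|\le\|f\|_{L^\infty}\nu'$, that is, $|b|\le\|f\|_{L^\infty}\,p$. Moreover,
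$$
b'(z)=\nu^{-2}(z)\int_{-\infty}^z\nu^2(f+2\nu^2b),
$$
which is polynomially bounded for $z\le0$. The bounds on higher derivatives follow from the differential equation. ∎

### A.2. Proof of Lemma 3.1

In the collar, $\Delta-|\nabla\phi|^2\partial_\phi^2$ contains at most one derivative in $\phi$. Also $\nabla\ell_0=h^{-1}p\nabla\phi+\frac12\nabla\log g$ and $|\nabla\phi|^2-g\in\mathcal O^{0,1}$. Hence, in the collar,
$$
\mathcal P-h^{-2}g\,\mathcal T\quad\text{maps}\quad\mathcal O^{q,m}\ \text{ into }\ \mathcal O^{q,m-1}.\tag{A.1}
$$
Let $\zeta$ be a cut-off equal to one on $(-\infty,\sigma_0/2]$ and supported in $(-\infty,\sigma_0)$.

*(a)* By a partition of unity, it suffices to treat two cases. If $f$ is supported in $\{\phi\ge\sigma_0/4\}$, take $b=-\frac12e^{-2\ell_0}f$. The error $h^3\mathcal Pb$ belongs to $\mathcal O^{q+3,0}$.

If $f$ is supported in $\{\phi\le\sigma_0/2\}$, extend $f/(hg)$ across $z=-3\Lambda$ by Seeley's linear extension operator, with support in $z\ge-3\Lambda-1$. Apply Lemma 2.2 for each $y$; by linearity, it applies to the $y$-derivatives as well. Multiplying the solution by $\zeta(\phi)$, we obtain $b\in\mathcal O^{q,-1}$. By (A.1), the error belongs to $\mathcal O^{q+3,-2}\subset\mathcal O^{q+1,0}$.

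*(b)* Put $f_0=f$. Given $f_m\in\mathcal O^{q,m-1}$ with $m\ge0$, define at fixed $y$
$$
\chi_m=\zeta(\phi)\,h^2\int_0^z\nu^{-2}(z_1)\int_{-3\Lambda}^{z_1}\nu^2\,\frac{f_m}g\,dz_2\,dz_1,\qquad f_{m+1}=f_m-\mathcal P\chi_m .
$$
We have $\nu^2\approx\langle z\rangle$ for $z\ge0$, and $\nu$ is increasing. So the integrals, together with the differential equation they solve, give $\chi_m\in\mathcal O^{q,m+1}$. By (A.1), $f_{m+1}\in\mathcal O^{q,m}$.

We now sum as in Borel's lemma. Each seminorm of $\zeta(r/t)\chi_m$ in $\mathcal O^{q,m}$ is $O(t)$. Hence, if $t_m$ decreases to zero fast enough, the function $\chi'=\sum_m\zeta(r/t_m)\chi_m$ satisfies
$$
\chi'-\sum_{m<n}\chi_m\in\mathcal O^{q,n+1}\quad\text{for every }n\ge0.
$$
It follows that $\nabla\chi'\in\mathcal O^{q,0}$, and that $f'=f-\mathcal P\chi'$ belongs to $\mathcal O^{q,m}$ for all $m$. In particular, $h^{\tau-q}f'$ is bounded in $C^\infty(D_h)$ for each $\tau>0$.

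Choose $c_h$ so that $\int_D\rho(f'+c_h)=0$. Solve $\operatorname{div}(\rho\nabla\chi'')=\rho(f'+c_h)$ by Lemma 2.3, and extend $\chi''$ to $D_h$ by a fixed extension operator. Then $h^{\tau-q}\chi''$ is bounded in $C^\infty$. Formula (3.1), applied to $F=2h^{\tau-q}\nabla\chi''$, gives
$$
\mathcal P\chi''-f'-c_h\in\mathcal O^{q+1,-1}.
$$
The function $\chi=\chi'+\chi''$ has the required properties. ∎

## References

[1] A. Aftalion and X. Blanc, Existence of vortex-free solutions in the Painlevé boundary layer of a Bose–Einstein condensate, J. Math. Pures Appl. 83 (2004).

[2] A. Aftalion, R. L. Jerrard and J. Royo-Letelier, Non-existence of vortices in the small density region of a condensate, J. Funct. Anal. 260 (2011).

[3] U. Al Khawaja, C. J. Pethick and H. Smith, Surface of a Bose–Einstein condensed atomic cloud, Phys. Rev. A 60 (1999).

[4] J. R. Anglin, Local vortex generation and the surface mode spectrum of large Bose–Einstein condensates, Phys. Rev. Lett. 87 (2001), 240401.

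[5] P. Antonelli, D. Marahrens and C. Sparber, On the Cauchy problem for nonlinear Schrödinger equations with rotation, Discrete Contin. Dyn. Syst. 32 (2012).

[6] M. S. Baouendi and C. Goulaouic, Régularité et théorie spectrale pour une classe d'opérateurs elliptiques dégénérés, Arch. Rational Mech. Anal. 34 (1969).

[7] A. Bonnet, S. J. Chapman and R. Monneau, Convergence of Meissner minimizers of the Ginzburg–Landau energy of superconductivity as $\kappa\to+\infty$, SIAM J. Math. Anal. 31 (2000).

[8] M. Correggi, F. Pinsker, N. Rougerie and J. Yngvason, Critical rotational speeds for superfluids in homogeneous traps, J. Math. Phys. 53 (2012).

[9] F. Dalfovo, S. Giorgini, M. Guilleumas, L. Pitaevskii and S. Stringari, Collective and single-particle excitations of a trapped Bose gas, Phys. Rev. A 56 (1997).

[10] F. Dalfovo, L. Pitaevskii and S. Stringari, Order parameter at the boundary of a trapped Bose gas, Phys. Rev. A 54 (1996).

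[11] R. Dubessy, T. Liennard, P. Pedri and H. Perrin, Critical rotation of an annular superfluid Bose–Einstein condensate, Phys. Rev. A 86 (2012).

[12] A. S. Fokas, A. R. Its, A. A. Kapaev and V. Yu. Novokshenov, *Painlevé Transcendents: The Riemann–Hilbert Approach*, AMS, 2006.

[13] R. P. Feynman, Application of quantum mechanics to liquid helium, Progress in Low Temperature Physics 1 (1955).

[14] C. Gallo and D. Pelinovsky, Eigenvalues of a nonlinear ground state in the Thomas–Fermi approximation, J. Math. Anal. Appl. 355 (2009); arXiv:0806.3516.

[15] C. Gallo and D. Pelinovsky, On the Thomas–Fermi ground state in a harmonic potential, Asymptot. Anal. 73 (2011); arXiv:0911.3913.

[16] D. Gilbarg and N. S. Trudinger, *Elliptic Partial Differential Equations of Second Order*, Springer, 2001.

[17] D. Grieser, Scales, blow-up and quasimode constructions, Contemp. Math. 700 (2017).

[18] S. P. Hastings and J. B. McLeod, A boundary value problem associated with the second Painlevé transcendent and the Korteweg–de Vries equation, Arch. Rational Mech. Anal. 73 (1980).

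[19] R. Ignat and V. Millot, The critical velocity for vortex existence in a two-dimensional rotating Bose–Einstein condensate, J. Funct. Anal. 233 (2006).

[20] S. Baldo, R. L. Jerrard, G. Orlandi and H. M. Soner, Vortex density models for superconductivity and superfluidity, Comm. Math. Phys. 318 (2013).

[21] H. Brezis, Semilinear equations in $\mathbb R^N$ without condition at infinity, Appl. Math. Optim. 12 (1984).

[22] G. Karali and C. Sourdis, The ground state of a Gross–Pitaevskii energy with general potential in the Thomas–Fermi limit, Arch. Rational Mech. Anal. 217 (2015); arXiv:1205.5997.

[23] L. Lassoued and P. Mironescu, Ginzburg–Landau type energy with discontinuous constraint, J. Anal. Math. 77 (1999).

[24] K. W. Madison, F. Chevy, W. Wohlleben and J. Dalibard, Vortex formation in a stirred Bose–Einstein condensate, Phys. Rev. Lett. 84 (2000).

[25] C. Raman, J. R. Abo-Shaeer, J. M. Vogels, K. Xu and W. Ketterle, Vortex nucleation in a stirred Bose–Einstein condensate, Phys. Rev. Lett. 87 (2001).

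[26] S. Serfaty, On a model of rotating superfluids, ESAIM Control Optim. Calc. Var. 6 (2001).

[27] S. Stringari, Collective excitations of a trapped Bose-condensed gas, Phys. Rev. Lett. 77 (1996).
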